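# The c-theorem for the planar Ising model in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sum rule of Zamolodchikov and Cardy for the Ising model on the square lattice. However the temperature and the magnetic field approach the critical point, $3\pi$ times the second moment of the two-point function of the trace of the stress-energy tensor tends to the central charge $\frac12$. In particular, at the critical temperature, $\sum_x|x|^2\langle\sigma_0;\sigma_x\rangle\sim\frac{32}{675\pi}H^{-2}$ as the field $H$ tends to zero. We deduce that on a torus with slowly varying couplings, the correction to the free energy is given by the Liouville action.

The model has no known exact solution in a field. We show that its scaling limit with position-dependent temperature and field is conformally covariant. Together with uniform bounds on truncated energy and spin correlations, this yields Ward identities which force the limit in the sum rule to be independent of the field.

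## 1. Introduction

The Ising model is the standard example of a system with a continuous phase transition. Onsager [23] computed its free energy on the square lattice in 1944, and much of what has been learned since rests on the free fermionic structure behind his solution. A magnetic field destroys this structure, and no exact solution is known in its presence.

Belavin, Polyakov and Zamolodchikov [3] proposed that the critical model is described by a conformal field theory of central charge $\mathbf c=\frac12$. At the critical point, this has largely been confirmed. In planar domains, the energy density was treated by Hongler and Smirnov [19], and the spin and mixed correlations by Chelkak, Hongler and Izyurov [8, 9]. On a torus, the partition function was analysed by Ferdinand and Fisher [16]. Izyurov, Kemppainen and Tuisku [20] computed the energy correlations there, together with the expectation of a traceless component of the stress-energy tensor. The spin correlations were then obtained by Bayraktaroglu and Izyurov [2].

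The theory also makes predictions away from the critical point, where the stress-energy tensor acquires a trace. Zamolodchikov's c-theorem [28] asserts that a certain function of the scale decreases from the central charge of the short-distance theory to that of the long-distance one. Cardy [7] wrote the total decrease as the second moment of the two-point function of the trace. This *sum rule* predicts that the central charge can be read off the correlations of a non-critical model. He checked it for the Ising model in zero field, using Hecht's formula [18] for the energy correlation. At the critical temperature in a field, it agrees numerically with form factor computations [11] based on the conjectural $E_8$ scattering theory [29]. When both temperature and field are perturbed, even the continuum theory is believed to be non-integrable.

On the mathematical side, near-critical scaling limits in zero field are constructed in [25, 26, 10]. At the critical temperature, the scaling limit in a field was constructed by Camia, Garban and Newman [5]. Its mass gap was proved by Camia, Jiang and Newman [6], and in another way by Klausen and Raoufi [21]. These works give the correct powers of the field. We know of no earlier proof of the sum rule with a non-zero field.

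In this paper we prove the sum rule for every approach to the critical point. The guiding idea, which is to let the length scale of the perturbation depend on the position, comes from the physics literature; see Osborn [24] and Komargodski [22]. We apply it to the magnetization at one point. Covariance under dilations and under the exponential map gives two identities for truncated three-point functions. They imply that the derivative of the second moment with respect to the field vanishes in the limit. The second moment therefore has the same limit as in zero field.

The main obstacle is the energy perturbation. Its variance diverges logarithmically, so it cannot be treated as a bounded change of measure (compare [17]). We bound the influence of arbitrary boundary spins on the energy density throughout the critical window (Section 4), and prove a mass gap that is uniform in the temperature (Section 5). We then obtain conformal covariance by integrating out the perturbation scale by scale on a Cantor set of almost full area (Section 6). The sum rule is proved in Section 7 and applied to the torus in Section 8.

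## 2. Main results

### 2.1. Setup and notation

The Ising model on $\mathbb Z^2$ has formal weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+H\sum_x\sigma_x)$, where the first sum is over edges and $H\ge0$. We write $\langle\cdot\rangle_{\beta,H}$ for the infinite-volume limit with plus boundary conditions. Joint cumulants are denoted by semicolons. Put $\beta_c=\frac12\log(1+\sqrt2)$ and
$$\epsilon_x=\frac12\sum_{y\sim x}\Big(\sigma_x\sigma_y-\frac1{\sqrt2}\Big),\qquad \theta_x=(\beta-\beta_c)\,\epsilon_x+\frac{15}8H\sigma_x .$$
The observable $\theta_x$ is the lattice version of the trace of the stress-energy tensor. Each perturbation enters it with the factor $2-\Delta$, where the scaling dimension $\Delta$ equals $1$ for the energy and $\frac18$ for the spin. For $(\beta,H)\neq(\beta_c,0)$, the natural length scale is
$$\xi=\max\big(|\beta-\beta_c|,H^{8/15}\big)^{-1}.$$

We also use inhomogeneous models on $\delta\mathbb Z^2$. Write $\mathsf E_x=\delta^{-1}\epsilon_x$, $\mathsf S_x=\delta^{-1/8}\sigma_x$ and $\sum^\delta_x=\delta^2\sum_x$. A *background* is a pair of real functions $(t,h)$ with $h\ge0$. It defines the model with weight
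$$\exp\Big(\beta_c\sum_{x\sim y}\sigma_x\sigma_y+\sum\nolimits^\delta_x\big(t(x)\mathsf E_x+h(x)\mathsf S_x\big)\Big).$$
A constant background corresponds to $\beta=\beta_c+\delta t$ and $H=\delta^{15/8}h$. We write $\langle\cdot\rangle^\tau_U$ for the model in $U$ with the outside spins fixed to $\tau$, and $\langle\cdot\rangle^{\rm f}_U$ for free boundary conditions.

### 2.2. Main results

**Theorem 1.** *As $(\beta,H)\to(\beta_c,0)$ in any manner, with $H\ge0$ and $(\beta,H)\ne(\beta_c,0)$,*
$$3\pi\sum_{x\in\mathbb Z^2}|x|^2\,\langle\theta_0;\theta_x\rangle_{\beta,H}\longrightarrow\frac12 .$$

At $\beta=\beta_c$, the statement involves spins only. Let $\xi_2$ be the second-moment correlation length, defined by $4\xi_2^2\sum_x\langle\sigma_0;\sigma_x\rangle=\sum_x|x|^2\langle\sigma_0;\sigma_x\rangle$.

**Corollary 2.** *At $\beta=\beta_c$, as $H\downarrow0$,*
$$H^2\sum_{x\in\mathbb Z^2}|x|^2\langle\sigma_0;\sigma_x\rangle\longrightarrow\frac{32}{675\pi},\qquad H\langle\sigma_0\rangle\,\xi_2^2\longrightarrow\frac8{45\pi}.$$

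We also obtain a monotone function of the scale which interpolates between the central charges $\frac12$ and $0$. It is a variant of Zamolodchikov's function, with strips in place of discs.

**Corollary 3.** *The function $\mathcal C(n)=6\pi\sum_{x:\,|x_1|\ge n}x_1^2\langle\theta_0;\theta_x\rangle_{\beta,H}$ is non-increasing in $n\ge2$. In the limit of Theorem 1, $\mathcal C(n)\to\frac12$ if $n/\xi\to0$, and $\mathcal C(n)\to0$ if $n/\xi\to\infty$.*

For the next result, let $\Lambda\subset\mathbb Z^2$ be a lattice of rank two, and let $\varphi$ be a smooth real function on $\mathbb T=\mathbb R^2/\Lambda$. On $\mathbb T_N=N^{-1}\mathbb Z^2/\Lambda$, put
$$\beta_x=\beta_c+(\beta-\beta_c)e^{\varphi(x)},\qquad H_x=He^{15\varphi(x)/8}.$$
Let $Z_N(\varphi)$ be the partition function with couplings $\frac12(\beta_x+\beta_y)$ and fields $H_x$. Let $P(\beta,H)$ be the infinite-volume pressure per site, and set
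$$\mathcal F_N(\varphi)=\log Z_N(\varphi)-\sum_{x\in\mathbb T_N}P(\beta_x,H_x).$$

**Theorem 4.** *Let $(\beta,H)\to(\beta_c,0)$ as in Theorem 1, with $\beta-\beta_c\le KH^{8/15}$ for some fixed $K$, and let $N/\xi\to\infty$. Then*
$$\mathcal F_N(\varphi)-\mathcal F_N(0)\longrightarrow-\frac1{48\pi}\int_{\mathbb T}|\nabla\varphi|^2 .$$

The limit is $-\frac{\mathbf c}{24\pi}\int|\nabla\varphi|^2$, the negative of Polyakov's anomaly [27] for the metric $e^{2\varphi}|dz|^2$.

The proofs rely on the following theorem. Domains are replaced by simply connected lattice approximations, and points by the nearest sites.

**Theorem 5.** *Let $f:\Omega\to\tilde\Omega$ be a conformal map between bounded, smooth, simply connected domains. Let $(\tilde t,\tilde h)$ be a continuous background with compact support in $\tilde\Omega$, and put*
$$t=|f'|\,\tilde t\circ f,\qquad h=|f'|^{15/8}\,\tilde h\circ f.$$
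*For distinct $x_1,\dots,x_n\in\Omega$, the two limits below exist, and*
$$\lim_{\delta\to0}\Big\langle\prod_i\mathsf S_{x_i}\Big\rangle^+_{\Omega,t,h}=\prod_i|f'(x_i)|^{1/8}\,\lim_{\delta\to0}\Big\langle\prod_i\mathsf S_{f(x_i)}\Big\rangle^+_{\tilde\Omega,\tilde t,\tilde h}.$$

For $t=0$, see [8, 5, 6]. For $h=0$ and constant $t$, convergence is studied in [26, 10].

## 3. Known results and a priori estimates

From now on, backgrounds satisfy $|t|\le M$ and $0\le h\le M$. Constants $c,C,\alpha>0$ may depend on $M$, and $\delta$ is small in terms of $M$. We put $B_r(x)=x+[-r,r]^2$, $d(x,y)=\max(\|x-y\|_\infty,\delta)$ and $\operatorname{osc}F=\sup F-\inf F$.

We use the Griffiths, FKG, GHS and Lebowitz inequalities. We also use the Edwards–Sokal coupling with the FK model, in which the field is represented by edges to a ghost vertex of spin $+1$. A *ferromagnet* is an Ising model with non-negative couplings and fields. The remaining inputs are as follows.

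**(K1)** [9]. For $t=h=0$ and plus boundary conditions in $\Omega$, the correlations $\langle\prod\mathsf S_{x_i}\prod\mathsf E_{z_j}\rangle$ converge uniformly on compact sets of distinct points. The limits are continuous and conformally covariant, with exponent $\frac18$ at each $x_i$ and $1$ at each $z_j$.

**(K2)** [19]. For $t=h=0$ and $r\geq\delta$, one has $\langle\mathsf E_0\rangle^+_{B_r}-\langle\mathsf E_0\rangle^{\rm f}_{B_r}\le C/r$. In the full plane, $\langle\mathsf E_0\rangle=0$.

**(K3)** [18]. In the full plane with $h=0$ and constant $t\ne0$, the exact solution gives, for $x\neq0$,
$$\langle\mathsf E_0;\mathsf E_x\rangle\to\frac{4\mu^2}{\pi^2}\big(K_1(\mu|x|)^2-K_0(\mu|x|)^2\big),\qquad\mu=4|t|,$$
where $K_0,K_1$ are the modified Bessel functions.

**(K4)** [14, 13, 15]. Let $H=0$ and $|\beta-\beta_c|\le M\delta$.

- (a) A rectangle of bounded size and aspect ratio, with sides at least a large multiple of $\delta$, has an open crossing in the long direction with FK probability at least $c$. The same holds for dual-open crossings. These bounds are uniform in boundary conditions imposed at a distance comparable to the size of the rectangle.
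- (b) For $\delta\le r\le1$, one has $\langle\sigma_0\rangle^+_{B_r}\le C(\delta/r)^{1/8}$. For $x,y$ in a fixed compact subset of a fixed open rectangle $T$, one has $\langle\sigma_x\sigma_y\rangle^{\rm f}_T\ge c\delta^{1/4}$.
- (c) If $\beta\le\beta_c-\delta/M$, then under any boundary conditions on $B_{3R}$, an open path joins $B_R$ to $\partial B_{2R}$ with probability at most $Ce^{-cR}$. If $\beta\ge\beta_c+\delta/M$, the same holds for dual-open paths.

Here we have expressed the near-critical estimates of [15] using the critical exponent $\frac18$ and Onsager's correlation length, which is of order $|\beta-\beta_c|^{-1}$. By monotonicity, (K4) extends to variable $t$.

**(K5)** [12]. Let $a,b$ be vertices of a finite Ising model with non-negative couplings. Among all real external fields, the difference $\langle\sigma_a\mid\sigma_b=1\rangle-\langle\sigma_a\mid\sigma_b=-1\rangle$ is largest at zero field.

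We first add the field to (K4). For a set of sites $A$, put $\mathsf h(A)=\delta^{15/8}\sum_{x\in A}h(x)$.

**Lemma 6.** *For $\delta\le r\le 1$ and all $\tau$,*
$$|\langle\mathsf S_x\rangle^\tau_{B_r(x)}|\le Cr^{-1/8}.\tag{3.1}$$
*Suppose that $\sum^\delta_{x\in U}(d(x,U^c)\wedge1)^{-1/8}$ is bounded. Let $\Phi=\sum^\delta_{x\in U}h(x)\mathsf S_x$, and let $\langle\cdot\rangle_0$ denote $\langle\cdot\rangle^+_U$ with the field switched off. Then $\langle\Phi\rangle_0$ and $\langle e^\Phi\rangle_0$ are bounded. Finally, (K4a) remains true in the field.*

*Proof.* By GHS and (K4b),
$$\langle\mathsf S_x;\mathsf S_y\rangle_0\le C(d(x,y)\wedge1)^{-1/4},\qquad \langle\mathsf S_x\rangle_0\le C(d(x,U^c)\wedge1)^{-1/8}.$$
By GHS, the magnetization in the field $sh$ is concave in $s\geq0$. Hence
$$\langle\mathsf S_x\rangle_U^+\le\langle\mathsf S_x\rangle_0+\langle\mathsf S_x;\Phi\rangle_0,\qquad \log\langle e^\Phi\rangle_0\le\langle\Phi\rangle_0+\tfrac12\langle\Phi;\Phi\rangle_0 .$$
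This gives the bounds on $\Phi$ and the upper bound in (3.1). For the lower bound, compare with minus boundary conditions in zero field.

The field makes open crossings more likely. In a wired box, it multiplies the FK law of the lattice edges by $e^{\mathsf h(\mathcal K_0)}\prod_{\mathcal K\neq\mathcal K_0}\cosh\mathsf h(\mathcal K)/\langle e^\Phi\rangle_0$. Here the product is over clusters, and $\mathcal K_0$ is the cluster of the boundary. This factor is at least $c$, which gives the bound on dual crossings. ∎

Consider an Ising model with non-negative couplings and arbitrary fields, and let $A,B$ be disjoint sets of sites. Contract them to vertices $\mathsf a,\mathsf b$, and let $p_{\pm\pm}$ be the joint law of $(\sigma_{\mathsf a},\sigma_{\mathsf b})$. Define the effective coupling $J(A,B)\ge0$ by
$$e^{4J(A,B)}=\frac{p_{++}p_{--}}{p_{+-}p_{-+}}=1+\frac{\langle\sigma_{\mathsf a};\sigma_{\mathsf b}\rangle}{4p_{+-}p_{-+}}.\tag{3.2}$$
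It does not depend on the fields on $A\cup B$. Accordingly, contracted vertices will carry no field.

**Lemma 7.** *If $F$ depends on the spins in $A$, then*
$$\operatorname{osc}\langle F\mid\sigma|_B\rangle\le4\tanh J(A,B)\operatorname{osc}F.$$
*Moreover, $\tanh J(A,B)$ is at most the zero-field FK probability that $\mathsf a$ and $\mathsf b$ are connected.*

*Proof.* Marginals of the Ising measure satisfy the FKG lattice condition. Thus the logarithm $u(\eta,\zeta)$ of the law of $(\sigma|_A,\sigma|_B)$ is supermodular, and
$$0\le u(\eta,\zeta)-u(\eta,-)-u(-,\zeta)+u(-,-)\le4J(A,B).$$
Every conditional law on $A$ is therefore at least $e^{-4J}$ times the one given $\zeta\equiv-$. The first claim follows from $1-e^{-4J}\le4\tanh J$.

A suitable field on $\mathsf a$ makes $\langle\sigma_{\mathsf a}\mid\sigma_{\mathsf b}=\pm1\rangle$ equal to $\pm\tanh J$. The second claim now follows from (K5). ∎

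By (K4a), there is thus $\alpha\in(0,1)$ with the following property. If $\delta\le\rho\le r\le1$ and $F$ depends on the spins in $B_\rho(x)$, then
$$\operatorname{osc}\big\langle F\mid\text{spins outside }B_r(x)\big\rangle\le C(\rho/r)^\alpha\operatorname{osc}F.\tag{3.3}$$
This holds on every subgraph of $\delta\mathbb Z^2$ and with arbitrary fields. In particular, it holds near a free or a plus boundary.

## 4. The energy density in the critical window

Let $O_x$ be $\mathsf E_x$ or $\mathsf S_x$, with $\Delta=1$ or $\frac18$ respectively. For $r\ge\delta$, let $O_x^{[r]}$ be its conditional expectation given the spins outside $B_r(x)$. For $r<\delta$, put $O_x^{[r]}=O_x$. By the Markov property, moments and cumulants do not change if each $O_x$ is replaced by $O_x^{[r]}$, where $r$ is at most a tenth of the distance from $x$ to the other points and to the boundary.

**Proposition 8.** *For $0<r\le1$, one has $\operatorname{osc}O_x^{[r]}\le Cr^{-\Delta}$.*

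For spins, this is (3.1). For the energy, it is a version of the stability of the mixing rate in [15], with variable couplings, a field, and boundary spins of both signs.

*Proof.* The claim is trivial for $r\le C\delta$. Let $D(r)$ be the supremum over backgrounds of $\langle\mathsf E_0\rangle^+_{B_r}-\langle\mathsf E_0\rangle^{\rm f}_{B_r}$.

*Step 1: $\operatorname{osc}\mathsf E_0^{[4r]}\le CD(r)$.* Fix the spins $\tau$ outside $B_{4r}$. Let $\phi$ be the FK measure in $B_{4r}$ with the outside and the ghost wired together. The edge marginal of the coupling with $\langle\cdot\rangle^\tau_{B_{4r}}$ is $\phi(\cdot\mid\mathcal A)$. Here $\mathcal A$ is the event that no open path joins a minus boundary spin to a plus one or to the ghost.

Let $\omega$ be the configuration of the edges with no endpoint in $B_r$, and let $\mathcal A'\supset\mathcal A$ be the event that $\omega$ contains no such path. If $\mathcal A'$ holds and there is a dual circuit in $B_{3r}$ around $B_{2r}$, then $\mathcal A$ holds. Both events are decreasing, so FKG and Lemma 6 give $\phi(\mathcal A)\ge c\,\phi(\mathcal A')$.

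Given $\omega$, some of the spins adjacent to $B_r$ are tied together, and some of the resulting groups $v_j$ are frozen to values $\tau_j$. Let $\langle\cdot\rangle_\omega^\tau$ be this model, and let $\langle\cdot\rangle_\omega$ be the ferromagnet with the same ties and nothing frozen. With $\Pi_\tau=\prod_j(1+\tau_j\sigma_{v_j})$, we have
$$\langle\mathsf E_0\rangle^\tau_\omega-\langle\mathsf E_0\rangle_\omega=\frac{\langle\mathsf E_0;\Pi_\tau\rangle_\omega}{\langle\Pi_\tau\rangle_\omega},\qquad\frac{\langle\Pi_\tau\rangle_\omega}{\langle\Pi_+\rangle_\omega}=\phi(\mathcal A\mid\omega).$$
Expanding the product and using Griffiths' inequality gives $|\langle\mathsf E_0;\Pi_\tau\rangle_\omega|\le\langle\mathsf E_0;\Pi_+\rangle_\omega$. Also, both $\langle\mathsf E_0\rangle_\omega$ and $\langle\mathsf E_0\rangle^+_\omega$ lie between $\langle\mathsf E_0\rangle^{\rm f}_{B_r}$ and $\langle\mathsf E_0\rangle^+_{B_r}$. Therefore
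$$|\langle\mathsf E_0\rangle^\tau_\omega-\langle\mathsf E_0\rangle^{\rm f}_{B_r}|\le\frac{2D(r)}{\phi(\mathcal A\mid\omega)} .$$
The mean of the right-hand side under $\phi(\cdot\mid\mathcal A)$ is $2D(r)\phi(\mathcal A')/\phi(\mathcal A)\le CD(r)$.

*Step 2: $D(r)\le C/r$.* Put $X(r)=1+\sup_{\delta\le\rho\le r}\rho D(\rho)$, and abbreviate $X=X(r/2)$. Multiply the background by $s\in[0,1]$. The derivative in $s$ of the difference defining $D(r)$ is
$$\sum\nolimits^\delta_z\big(\langle\mathsf E_0;V_z\rangle^+_{B_r}-\langle\mathsf E_0;V_z\rangle^{\rm f}_{B_r}\big),\qquad V_z=t(z)\mathsf E_z+h(z)\mathsf S_z,$$
with absent edges omitted from $V_z$. By Step 1, smoothing either observable at a radius $\rho\le r/2$ leaves an oscillation of at most $CX/\rho$.

Suppose first that $\rho=d(0,z)\le r/8$. Smooth both observables at radius $\rho/10$. Both measures are mixtures of the measures $\langle\cdot\rangle^\tau_{B_{r/2}}$. By (3.3), the two covariances differ by at most $CX^2\rho^{-2}(\rho/r)^\alpha$.

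For the other $z$, let $\rho=d(z,B_r^c)\wedge(r/100)$. Smooth $\mathsf E_0$ at radius $r/100$ and $V_z$ at radius $\rho/10$. By (3.3) around $z$, each covariance is at most $CX^2(r\rho)^{-1}(\rho/r)^\alpha$ in absolute value.

Each of these bounds sums to at most $CX^2$. Using (K2) at $s=0$, we obtain
$$X(r)\le C_0+C_1\,r\,X(r/2)^2,$$
where $C_0$ is taken large enough to cover $r\le C\delta$. By induction, $X(r)\le2C_0$ for $r\le(4C_0C_1)^{-1}$. Since $D$ is non-increasing, the bound extends to all $r\le1$. ∎

## 5. Exponential decay of truncated correlations

Call a set *small* if it is a union of at most four boxes of radius at most $1$. Write $A_R$ for the $R$-neighbourhood of $A$. The next proof uses backbone weights as in Aizenman and Fernández [1]. Klausen and Raoufi [21] also combine the backbone with crossing estimates, at $\beta=\beta_c$.

**Lemma 9.** *Let a small set $A$ be contracted to a vertex $\mathsf a$. If $h\ge1/M$ on $A_R$, then*
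$$\langle\sigma_{\mathsf a}\rangle^+_{A_R}-\langle\sigma_{\mathsf a}\rangle^{\rm f}_{A_R}\le Ce^{-cR}.$$

*Proof.* Assume that $R$ is large. Let $G$ be the graph of the plus model, with the outside identified with the ghost, and let $J_e$ be its couplings. The high-temperature expansion of $\langle\sigma_{\mathsf a}\rangle^+$ runs over the subgraphs whose odd vertices are $\mathsf a$ and the ghost.

Explore such a subgraph by a walk from $\mathsf a$. At each site, examine the unexamined lattice edges counterclockwise from the edge of arrival, and the ghost edge last. At $\mathsf a$, use any fixed order. Follow the first edge found to be present. Stop at the ghost, or at the first site $v$ with a neighbour outside $A_R$. If $\gamma$ is the walk and $\bar\gamma$ the set of examined edges, then
$$\langle\sigma_{\mathsf a}\rangle^+_{A_R}=\sum_{\gamma\to\text{ghost}}w(\gamma)+\sum_v\sum_{\gamma\to v}w(\gamma)\langle\sigma_v\rangle_{G\setminus\bar\gamma},\qquad w(\gamma)=\frac{\prod_{e\in\gamma}\tanh J_e}{\langle\prod_{xy\in\bar\gamma}(1+\sigma_x\sigma_y\tanh J_{xy})\rangle_{G\setminus\bar\gamma}} .$$
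By Griffiths' inequality, the weights increase when we pass to free boundary conditions. So the first sum is at most $\langle\sigma_{\mathsf a}\rangle^{\rm f}_{A_R}$.

Let $w_0$ be the weight in zero field. The edge from $v$ to the outside has not been examined, so $\langle\sigma_v\rangle_{G\setminus\bar\gamma}\ge c$. The same expansion then gives $\sum_v\sum_{\gamma\to v}w_0(\gamma)\le C$. It therefore suffices to show, for walks ending at such a $v$, that
$$\log\frac{w_0(\gamma)}{w(\gamma)}=\int_0^1\sum_x\delta^{15/8}h(x)\big(\langle\sigma_x\rangle_{G,sh}-\langle\sigma_x\rangle_{G\setminus\bar\gamma,sh}\big)\,ds\ge cR.\tag{5.1}$$
All summands are non-negative.

Fix $s\ge\frac12$, and let $\omega$ be the FK configuration of lattice edges on $G$, with law $\phi$. Let $\mathcal K_x$ and $\mathcal K'_x$ be the clusters of $x$ in $\omega$ and in $\omega\setminus\bar\gamma$. Set $\mathsf h=\infty$ for clusters that reach the outside. The FK measure on $G\setminus\bar\gamma$ is stochastically smaller than $\phi$, so
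$$\langle\sigma_x\rangle_{G,sh}-\langle\sigma_x\rangle_{G\setminus\bar\gamma,sh}\ge\phi\big[\tanh s\mathsf h(\mathcal K_x)-\tanh s\mathsf h(\mathcal K'_x)\big].\tag{5.2}$$

Because of the counterclockwise rule, the duals of the edges of $\bar\gamma$ contain a path that follows $\gamma$ after its last visit to $\mathsf a$. Choose $cR$ disjoint boxes of radius $10$ centred on this path, at distance at least $10$ from $A$ and from $A_R^c$. We show that each box contributes at least $c$ to the integrand in (5.1).

After a translation and a rotation, the box is $B_{10}$ and the dual path crosses $[0,3]\times[-3,3]$ from left to right. Let $\mathcal W$ be the event that $[0,1]\times[-7,4]$ and $[2,3]\times[-7,4]$ have vertical dual-open crossings, and that $[0,3]\times[-7,-6]$ has a horizontal one. By Lemma 6 and FKG, $\phi(\mathcal W)\ge c$. Put
$$T=(1,2)\times(-6,6),\qquad Q_1=[\tfrac43,\tfrac53]\times[-5,-4],\qquad Q_2=[\tfrac43,\tfrac53]\times[4,5].$$
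On $\mathcal W$, for each $x\in Q_1$, the cluster $\mathcal K'_x$ lies in $B_{10}$ and misses $Q_2$.

Let $\mathcal N$ be $\delta^{15/4}$ times the number of pairs in $Q_1\times Q_2$ that are connected inside $T$. Under the free zero-field measure in $T$, its mean is at least $c$ by (K4b). Its second moment is at most $C$, by the Lebowitz inequality and (K4b). By the Paley–Zygmund inequality and stochastic domination, $\phi(\mathcal W,\ \mathcal N\ge c)\ge c'$.

Let $\mathcal N'$ be $\delta^{15/4}$ times the number of connected pairs of sites in $B_{10}$. By (3.1), $\phi[\mathcal N']\le C$. With probability at least $c'/2$, we thus have $\mathcal W$, $\mathcal N\ge c$ and $\mathcal N'\le C'$ simultaneously. On this event, $\mathsf h(\mathcal K_x\cap B_{10})$ is bounded. Hence, for $x\in Q_1$, the bracket in (5.2) is at least $c\,\mathsf h(\mathcal K_x\cap Q_2)$. Summing over $x\in Q_1$ with weights $\delta^{15/8}h(x)$ gives at least $c\mathcal N$. This proves (5.1). ∎

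A background on $\delta\mathbb Z^2$ is *massive* if one of the following holds everywhere:
$$\text{(I) } h\ge1/M,\qquad\text{(II) } t\le-1/M,\qquad\text{(III) } t\ge1/M .$$
Its infinite-volume plus state is denoted by $\langle\cdot\rangle$.

**Proposition 10.** *Let the background be massive, and let $F,F'$ depend on the spins in small sets $A,B$ respectively.*

*(i) In cases (I) and (II), let $\langle\cdot\rangle'$ be any ferromagnet that agrees with the given one on $A_R$ and on the edges leaving it. Then $|\langle F\rangle'-\langle F\rangle^+_{A_R}|\le Ce^{-cR}\operatorname{osc}F$.*

*(ii) In all cases, if $A$ and $B$ are at distance $R$, then $|\langle F;F'\rangle|\le Ce^{-cR}\operatorname{osc}F\operatorname{osc}F'$.*

*Proof.* We may work in a large finite volume and assume that $R$ is large. In case (II), both claims follow from Lemma 7 and (K4c), applied in boundedly many annuli halfway between $A$ and $A_R^c$.

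For the other cases, we first check that $\sigma_{\mathsf a}=-1$ has probability at least $c$ in the contracted model, whatever the spins outside $A_2$. By FKG, we may take these spins to be plus. In zero field, the claim follows from (K4a). The field multiplies the probability by $\langle e^\Phi\mid\sigma_{\mathsf a}=-1\rangle/\langle e^\Phi\rangle$, where $U=A_2\setminus A$ and the expectations are in zero field. This ratio is at least $c$ by FKG, Jensen's inequality and Lemma 6.

Consider (i) in case (I). By FKG, the density of $\langle\cdot\rangle^+_{A_R}$ with respect to $\langle\cdot\rangle'$, restricted to $A$, is increasing. The ratio of its maximum to its minimum is therefore the ratio of the odds of $\sigma_{\mathsf a}=1$ in the two contracted models. Both magnetizations of $\mathsf a$ lie between the two values in Lemma 9, and both are at most $1-c$. So the ratio is $1+O(e^{-cR})$, which proves (i).

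For (ii), we have $p_{+-},p_{-+}\ge c$. By (3.2) and Lemma 7, it suffices to bound $\langle\sigma_{\mathsf a};\sigma_{\mathsf b}\rangle$. This is at most $2(\langle\sigma_{\mathsf a}\mid\sigma_{\mathsf b}=1\rangle-\langle\sigma_{\mathsf a}\rangle)$, so Lemma 9 settles case (I).

In case (III), condition on $\sigma_{\mathsf b}=-1$ and on the connected component of minus spins containing $\mathsf b$. If this component misses $\mathsf a$, then by FKG the conditional mean of $\sigma_{\mathsf a}$ is at least $\langle\sigma_{\mathsf a}\mid\sigma_{\mathsf b}=1\rangle$. Hence the covariance is at most four times the probability that a path of minus spins joins $A$ to $B$. Such a path is surrounded by a spin interface, which is a dual-open FK circuit. The circuit has diameter at least $R$ and surrounds a point of $A$. Summing (K4c) over dyadic scales bounds its probability by $Ce^{-cR}$. ∎

**Proposition 11.** *Let the background be massive, and let $2\le k\le4$. Let $O_i$ be $\mathsf E_{x_i}$ or $\mathsf S_{x_i}$, of dimension $\Delta_i$. Put $d_i=1\wedge\min_{j\ne i}d(x_i,x_j)$ and $D=\max_{i,j}d(x_i,x_j)$. Then*
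$$|\langle O_1;\dots;O_k\rangle|\le C\Big(\frac{\min_id_i}{D\wedge1}\Big)^{\alpha/4}e^{-cD}\prod_id_i^{-\Delta_i}.\tag{5.3}$$
*Consequently, for some $c'>0$,*
$$\sum\nolimits^\delta_{x_2}\cdots\sum\nolimits^\delta_{x_k}e^{c'D}\,|\langle O_1;\dots;O_k\rangle|\le C,\tag{5.4}$$
*except when $k=2$ and both observables are energies. In that case, (5.4) holds with an extra factor $|x_1-x_2|$ in the sum.*

*Proof.* Smooth $O_i$ at radius $d_i/10$ and subtract a constant. By Proposition 8, the resulting variables are bounded by $Cd_i^{-\Delta_i}$. Suppose that they split into two groups whose mixed moments factorize up to $\eta$ times the product of the corresponding bounds. Then the cumulant is at most $C\eta\prod d_i^{-\Delta_i}$, since it vanishes when the factorization is exact.

Let $\ell_1\le\dots\le\ell_{k-1}$ be the edge lengths of a minimal spanning tree of the points, so that $\ell_{k-1}\asymp D$. Cutting the longest edge and using Proposition 10(ii) gives $\eta=Ce^{-cD}$.

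For $k\ge3$, put $\ell_j'=\ell_j\wedge1$ and choose $j$ with $\ell'_j/\ell'_{j+1}\le(\ell'_1/\ell'_{k-1})^{1/2}$. The points linked to the closest pair by the $j$ shortest edges form a group of diameter at most $3\ell_j$. It is at distance at least $\ell_{j+1}$ from the other points. So (3.3) gives $\eta=C(\ell'_1/\ell'_{k-1})^{\alpha/2}$. The geometric mean of the two bounds is (5.3).

For (5.4), split the sum according to the dyadic sizes of the $\ell_j$. The volume of each class is $O(\prod\ell_j^2)$. The product $\prod d_i^{-\Delta_i}$ is at most $(\ell_1')^{-2}(\ell_2')^{-1}$ for $k=3$, and at most $(\ell_1'\ell_2')^{-2}$ for $k=4$. With the other two factors in (5.3), the dyadic sums converge. The case $k=2$ is immediate. ∎

In cases (I) and (II), Proposition 10(i) lets us approximate a bounded change of the background by finitely supported ones. Together with Proposition 11, this justifies differentiating expectations with respect to the background, the derivatives being the usual sums of cumulants. For constant backgrounds with $H>0$, this differentiation is classical.

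## 6. The near-critical scaling limit

In this section we prove Theorem 5. Constants may depend on all the data of the theorem. Write $\mathbf x=\{x_1,\dots,x_n\}$ and $\mathsf S_{\mathbf x}=\prod_i\mathsf S_{x_i}$.

*Step 1: reduction to $h=0$.* With $\Phi=\sum^\delta_xh(x)\mathsf S_x$, we have
$$\langle\mathsf S_{\mathbf x}\rangle_{t,h}=\langle\mathsf S_{\mathbf x}e^\Phi\rangle_{t,0}/\langle e^\Phi\rangle_{t,0}.$$
Expand the exponentials. All terms are non-negative, and by Lemma 6 both series remain bounded when $\Phi$ is doubled. Their tails are therefore small uniformly in $\delta$.

Each term is a Riemann sum of spin correlations. By (3.1), these are bounded by $C\prod d_i^{-1/8}$, with $d_i$ as in Proposition 11. This function is integrable, because the graph joining each point to its nearest neighbour is a forest in which each edge is used at most twice. By dominated convergence and a change of variables, it suffices to treat $h=0$.

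*Step 2: removing $t$ from a set of small area.* By Proposition 8 and (3.1), we have $|\langle\mathsf S_{\mathbf x};\mathsf E_z\rangle|\le Cd(z,\mathbf x)^{-9/8}$ for $z\in\operatorname{supp}t$, uniformly in the background. Interpolate linearly and apply Hölder's inequality. It follows that setting $t$ to zero on a set of sites $W$ changes $\langle\mathsf S_{\mathbf x}\rangle$ by at most
$$C(\delta^2|W|)^{1/3}.\tag{6.1}$$

*Step 3: a Cantor set.* Put $b=\alpha/4$ and $a=b/10$. For a small $\rho_0$, define
$$\rho_{k+1}=\rho_k^{1+a},\qquad L_k=\rho_k/\rho_{k+1}=\rho_k^{-a},\qquad g_k=\rho_kL_k^{-1/2}.$$
Generation $0$ consists of the squares of the grid $\rho_0\mathbb Z^2$ that meet $\operatorname{supp}t$ and are at distance at least $\rho_0$ from $\mathbf x$. The children of a square $Q$ of generation $k$ are the squares of the grid $\rho_{k+1}\mathbb Z^2$ that lie in $Q$ at distance at least $g_k$ from $\partial Q$. There are at most $L_k^2$ of them.

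Let $\Gamma_k$ be the union of generation $k$, and let $\Gamma=\bigcap_k\Gamma_k$. The fraction of the area lost at step $k$ is $O(L_k^{-1/2})$. Hence $\operatorname{supp}t\setminus\Gamma$ has area $O(\rho_0^{a/2})$.

Let $k_*$ be the last index with $\rho_{k_*}\ge\delta^{1-a}$, and put $t_\delta=t\mathbf 1_{\Gamma_{k_*+1}}$. Since $\rho_{k_*+1}/\delta\to\infty$, the measures $\sum^\delta_zt_\delta(z)\delta_z$ converge weakly to $t\mathbf 1_\Gamma\,d^2z$. By (6.1), replacing $t$ by $t_\delta$ changes $\langle\mathsf S_{\mathbf x}\rangle$ by $O(\rho_0^{a/6})+o(1)$.

*Step 4: integrating out the small squares.* For a square $Q$ of generation $k\le k_*$, let $\mathbb E_Q$ be the *critical* conditional expectation that averages over the sites of $Q$ at distance more than $2\delta$ from $\partial Q$. Put
$$Y_Q=\sum\nolimits^\delta_{z\in Q}t_\delta(z)\mathsf E_z,\qquad X_Q=\mathbb E_QY_Q,\qquad u_Q=\log\mathbb E_Qe^{Y_Q}.$$
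The critical full-plane mean of $\mathsf E_z$ is zero. Proposition 8 therefore gives
$$|X_Q|\le C\rho_k^2/g_k=C\rho_k^{1-a/2}.$$
For $k<k_*$, the Markov property gives, with sums over the children $Q'$ of $Q$,
$$X_Q=\mathbb E_Q\sum X_{Q'},\qquad u_Q=\mathcal R\Big(\sum u_{Q'}\Big),\qquad\text{where }\mathcal R(U)=\log\mathbb E_Qe^U.$$
For $m\le k_*$, define $u_Q^m=\log(1+X_Q)$ in generation $m$. Define $u^m_Q$ in earlier generations by the same recursion as $u_Q$. We claim that if $\rho_0$ is small, then in generation $k$, whenever the quantities are defined,
$$\operatorname{osc}(u_Q-X_Q)\le\rho_k^{2-b},\qquad\operatorname{osc}(u^m_Q-X_Q)\le\rho_k^{2-b},\tag{6.2}$$
$$\operatorname{osc}(u_Q-u^m_Q)\le2^{k-m+1}\rho_k^{2-b}.\tag{6.3}$$

We argue by downward induction on $k$. In generation $k_*$, we have $\delta\ge\rho_{k_*}^{1+3a}$, so $|Y_Q|\le C\rho_{k_*}^2/\delta\le C\rho_{k_*}^{1-3a}$. The first bound in (6.2) follows, since $6a<b$. The second holds in generation $m$ by the bound on $X_Q$.

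For the induction step, let $U,U'$ be any two of the sums $\sum u_{Q'}$, $\sum u^m_{Q'}$ and $\sum X_{Q'}$. Their oscillations are at most
$$\eta:=CL_k^2\rho_{k+1}^{1-a/2}\le C\rho_k^{1-2a}.$$
Tilting $\mathbb E_Q$ by $e^{sU+(1-s)U'}$ changes its density by $O(\eta)$. Integrating over $s\in[0,1]$ gives
$$\mathcal R(U)-\mathcal R(U')=\mathbb E_Q(U-U')+O\big(\eta\operatorname{osc}(U-U')\big).$$
Suppose that each child contributes to $U-U'$ a term of oscillation at most $\kappa\rho_{k+1}^{2-b}$. By (3.3), applying $\mathbb E_Q$ reduces the oscillation of that term by the factor $C(\rho_{k+1}/g_k)^\alpha=CL_k^{-\alpha/2}$. Since $\eta\le L_k^{-\alpha/2}$, we get
$$\operatorname{osc}\big(\mathcal R(U)-\mathcal R(U')\big)\le C\kappa L_k^{2-\alpha/2}\rho_{k+1}^{2-b}=C\kappa L_k^{-b}\rho_k^{2-b}\le\tfrac\kappa2\rho_k^{2-b}.$$
Moreover, $\operatorname{osc}\big(\mathcal R(\sum X_{Q'})-X_Q\big)\le C\eta^2\le\frac12\rho_k^{2-b}$. These two estimates prove (6.2). Now (6.3) holds for $k=m$ by (6.2), and the first estimate propagates it to smaller $k$.

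*Step 5: passing to the limit.* Let $\langle\cdot\rangle_c$ be the critical plus measure in $\Omega$. With sums over generation $0$,
$$\langle\mathsf S_{\mathbf x}\rangle_{t_\delta}=\langle\mathsf S_{\mathbf x}e^{\sum u_Q}\rangle_c\big/\langle e^{\sum u_Q}\rangle_c.$$
We may smooth the spins at radius $\rho_0/10$, which makes them bounded uniformly in $\delta$. By (6.3), replacing $u_Q$ by $u_Q^m$ changes the ratio by at most $C(\rho_0)2^{-m}$. By the Markov property, the new ratio is
$$\frac{\big\langle\mathsf S_{\mathbf x}\prod_Q(1+Y_Q)\big\rangle_c}{\big\langle\prod_Q(1+Y_Q)\big\rangle_c},\tag{6.4}$$
with products over generation $m$.

Fix $m$ and $\rho_0$. The denominator equals $\langle\prod(1+X_Q)\rangle_c$, so it is bounded away from zero. In each term of the expanded products, the marked points are at distance at least $g_m$ from one another. By (K1), the ratio (6.4) converges as $\delta\to0$. In the limit, each $Y_Q$ becomes the integral of an energy insertion over $Q\cap\Gamma$ against $t(z)\,d^2z$.

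Repeat the construction in $\tilde\Omega$ with the sets $f(Q)$ in place of the squares. Diameters and margins change by bounded factors, so all the estimates remain valid. By the covariance in (K1) and the identity $t=|f'|\,\tilde t\circ f$, the two limits of (6.4) differ exactly by the factor $\prod|f'(x_i)|^{1/8}$.

Thus, after multiplying the second sequence in Theorem 5 by this factor, both sequences eventually lie within $C\rho_0^{a/6}+C(\rho_0)2^{-m}$ of the same number. Letting $m\to\infty$ and then $\rho_0\to0$ proves the theorem. ∎

## 7. Proofs of Theorem 1 and its corollaries

Fix a constant background $(t,h)$ with $h>0$. Constants may now depend on it. For a continuous function $\varphi$ with $|\varphi|\le3$, let $m[\varphi]=\langle\mathsf S_0\rangle$ in the full plane with background $(te^\varphi,he^{15\varphi/8})$. Put
$$\Theta_x=t\mathsf E_x+\tfrac{15}8h\mathsf S_x,\qquad\hat\Theta_x=t\mathsf E_x+\big(\tfrac{15}8\big)^2h\mathsf S_x .$$
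The first two derivatives of $m$ at $\varphi=0$ are
$$m'[\psi]=\sum\nolimits^\delta_x\psi(x)\langle\mathsf S_0;\Theta_x\rangle,$$
$$m''[\psi,\chi]=\sum\nolimits^\delta_x\sum\nolimits^\delta_y\psi(x)\chi(y)\langle\mathsf S_0;\Theta_x;\Theta_y\rangle+\sum\nolimits^\delta_x\psi(x)\chi(x)\langle\mathsf S_0;\hat\Theta_x\rangle.\tag{7.1}$$
By (5.4), these are bounded uniformly in $\delta$ for $\psi,\chi$ of polynomial growth. Truncating such functions at distance $R$ changes them by $O(e^{-cR})$. Also by (5.4), if $|\varphi(x)|\le\eta(1+|x|^2)$, then
$$m[\varphi]=m[0]+m'[\varphi]+\tfrac12m''[\varphi,\varphi]+O(\eta^3).\tag{7.2}$$

**Lemma 12.** *Let $f$ be conformal in a neighbourhood of the disc $\{|z|\le R\}$, with $f(0)=0$. Let $\varphi,\tilde\varphi$ be as above, with $\varphi=\tilde\varphi\circ f+\log|f'|$ on this disc. Then*
$$\limsup_{\delta\to0}\big|m[\varphi]-|f'(0)|^{1/8}m[\tilde\varphi]\big|\le Ce^{-cR}.$$

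*Proof.* Take a continuous cut-off function with compact support in the open disc, equal to $1$ on $\{|z|\le R/2\}$. Multiply the first background by this function, and the second by its image under $f$. Theorem 5 applies to the resulting models in the disc and in its image. By Koebe's theorem, each of them agrees with the corresponding full-plane model on $B_{cR}$. Apply Proposition 10(i) to $\mathsf S_0^{[1/2]}$. ∎

**Proposition 13.** *As $\delta\to0$, for $j=1,2$,*
$$m''[x_j,x_j]\to0,\qquad m''[1,|x|^2]+\tfrac{15}8m'[|x|^2]\to0,\qquad m'[1]-\tfrac18m[0]\to0 .$$

*Proof.* In each case we let $\delta\to0$ and then $R\to\infty$.

Let $\psi$ be the coordinate $x_1$ truncated to $[-R,R]$, and let $a=\pm1/R$. The map $f(z)=(e^{az}-1)/a$ is conformal near $\{|z|\le R\}$, and $\log|f'|=ax_1$. Apply Lemma 12 with $\varphi=a\psi$ and $\tilde\varphi=0$. Adding the expansions (7.2) for the two signs of $a$ gives
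$$R^{-2}m''[x_1,x_1]=O(R^{-3})+o(1).$$
This proves the first claim for $j=1$, and $j=2$ follows by symmetry.

Next, let $p(x)=|x|^2\wedge R^2$, $b=R^{-2}$ and $a=\pm b$. Lemma 12 for $f(z)=e^bz$ gives
$$m[b+ap]=e^{b/8}\,m[a\,p(e^{-b}\,\cdot)]+O(e^{-cR})+o(1).$$
Subtracting the relations for the two signs of $a$ and using (7.2), we get
$$2b\,m'[|x|^2]+2b^2m''[1,|x|^2]=2b\,e^{-15b/8}m'[|x|^2]+O(b^3)+o(1).$$
Dividing by $2b^2$ proves the second claim. The same relation with $a=0$ proves the third. ∎

*Proof of Theorem 1.* For constant backgrounds $(t,h)\ne(0,0)$, put
$$\mathcal M_\delta(t,h)=\sum\nolimits^\delta_x|x|^2\langle\Theta_0;\Theta_x\rangle .$$
Since $\theta_x=\delta^2\Theta_{\delta x}$, this is exactly the sum in Theorem 1. We must show that it tends to $1/(6\pi)$.

Let $h>0$. Differentiating and using translation invariance gives
$$\partial_h\mathcal M_\delta=\tfrac{15}4m'[|x|^2]+\sum\nolimits^\delta_x\sum\nolimits^\delta_y|x-y|^2\langle\mathsf S_0;\Theta_x;\Theta_y\rangle .$$
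Expand $|x-y|^2$ and compare with (7.1). The terms containing $\hat\Theta$ cancel, and we obtain the exact identity
$$\partial_h\mathcal M_\delta=2\Big(m''[1,|x|^2]+\tfrac{15}8m'[|x|^2]\Big)-2m''[x_1,x_1]-2m''[x_2,x_2].$$
By Proposition 13, $\partial_h\mathcal M_\delta(t,h)\to0$ for every $t$ and every $h>0$.

Fix $t\ne0$. The backgrounds with $0\le h\le1$ are massive of type (II) or (III), with a common $M$. By Proposition 11, $\partial_h\mathcal M_\delta$ is bounded uniformly in $h\in(0,1]$ and in $\delta$. Since the plus state is right-continuous in the field, $\mathcal M_\delta$ is also continuous at $h=0$. By dominated convergence,
$$\mathcal M_\delta(t,h)-\mathcal M_\delta(t,0)\to0\quad\text{uniformly in }h\in[0,1].$$

The value at $h=0$ is Cardy's computation [7]. We have $\int_0^\infty u^3K_1(u)^2du=\frac23$ and $\int_0^\infty u^3K_0(u)^2du=\frac13$. Using (K3), with (5.3) for domination, we get
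$$\mathcal M_\delta(t,0)\to t^2\cdot\frac{4\mu^2}{\pi^2}\cdot\frac{2\pi}{3\mu^4}=\frac1{6\pi}.$$

Finally, the backgrounds with $h=1$ and $|t|\le1$ are massive of type (I). By Proposition 11, $\partial_t\mathcal M_\delta(t,1)$ is bounded uniformly. Hence the convergence $\mathcal M_\delta(t,1)\to1/(6\pi)$ extends to $t=0$ and is uniform in $t\in[-1,1]$.

The convergence is therefore uniform on the set $\max(|t|,h)=1$. Every $(\beta,H)\neq(\beta_c,0)$ corresponds to a point of this set for $\delta=1/\xi$. ∎

*Proof of Corollary 2.* The first limit is $(8/15)^2/(6\pi)$. For $t=0$ and $h=1$, the quantity $m[0]$ is bounded away from zero by [4]. The last relation in Proposition 13 then reads $H\sum_x\langle\sigma_0;\sigma_x\rangle\sim\frac1{15}\langle\sigma_0\rangle$. So the second limit is $\frac{15}4$ times the first. ∎

*Proof of Corollary 3.* Let $n\ge2$. Apply reflection positivity in the line $x_1=n/2$ to $\sum_{j=1}^L(\theta_{(0,j)}-\langle\theta_0\rangle)$. Dividing by $L$ and letting $L\to\infty$ gives $\sum_j\langle\theta_0;\theta_{(n,j)}\rangle\ge0$, which is the monotonicity.

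By lattice symmetry, $\mathcal C(1)$ is the left-hand side in Theorem 1. By (5.3) with $\delta=1/\xi$, we have $|\mathcal C(n)-\mathcal C(1)|\le Cn/\xi$ and $|\mathcal C(n)|\le Ce^{-cn/\xi}$. ∎

## 8. The Liouville action on a torus

We now prove Theorem 4. Rescale $\mathbb T_N$ to have mesh $\delta=1/\xi$. Its size is then of order $\ell=N\delta\to\infty$, and $\varphi$ becomes $\varphi_\ell=\varphi(\cdot/\ell)$. By the hypothesis on $(\beta,H)$, all backgrounds below are massive of type (I) or (II), with $M$ depending only on $K$ and $\varphi$.

For $s\in[0,1]$ and a site $x$, let $\lambda=(te^{s\varphi_\ell(x)},he^{15s\varphi_\ell(x)/8})$, regarded as a constant background. Define $\Theta$ and $\hat\Theta$ using $\lambda$. For a bounded function $v$, let $\lambda^v$ be the background obtained by multiplying the components of $\lambda$ by $e^v$ and $e^{15v/8}$. Let $q[v]$ be the expectation of the fixed observable $\Theta_0$ in the plane with background $\lambda^v$.

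Differentiate the partition function and the pressure in $s$. By Propositions 8 and 10(i), we may replace the torus by its universal cover, so that
$$\frac d{ds}\mathcal F_N(s\varphi)=\sum\nolimits^\delta_x\varphi_\ell(x)\big(q[v_x]-q[0]\big)+O(\ell^2e^{-c\ell}),\qquad v_x(y)=s\big(\varphi_\ell(x+y)-\varphi_\ell(x)\big).\tag{8.1}$$

The derivatives of $q$ are given by the formulas for $m'$ and $m''$, with $\Theta_0$ in place of $\mathsf S_0$. Since $|v_x(y)|\le C|y|/\ell$, Proposition 11 applies to every term, including the two-point function of the energy. Expand $q$ and $v_x$ to second order, and use the symmetries of the square lattice. This gives
$$q[v_x]-q[0]=\frac s4\,\nabla^2\varphi_\ell(x)\,\mathcal M_\delta(\lambda)+\frac{s^2}2|\nabla\varphi_\ell(x)|^2\,q''[y_1,y_1]+O(\ell^{-3}),\tag{8.2}$$
where $\nabla^2$ is the Laplacian.

It remains to show that $q''[y_1,y_1]\to0$. Put $I=\sum^\delta_y\sum^\delta_z|y|^2\langle\Theta_0;\Theta_y;\Theta_z\rangle$. By translation invariance and the symmetry of cumulants, the same sum with $|y-z|^2$ in place of $|y|^2$ also equals $I$. So the sum with $y\cdot z$ equals $I/2$, and
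$$4q''[y_1,y_1]=I+2\sum\nolimits^\delta_y|y|^2\langle\Theta_0;\hat\Theta_y\rangle=\frac d{db}\Big|_{b=0}\mathcal M_\delta(\lambda^b).$$
By Theorem 1, $\mathcal M_\delta(\lambda^b)\to1/(6\pi)$ uniformly in $x$, $s$ and $|b|\le1$. By Proposition 11, its second derivative in $b$ is bounded. Hence its first derivative at $b=0$ tends to zero, uniformly in $x$ and $s$.

The rescaled torus has area $O(\ell^2)$. Substituting (8.2) into (8.1) therefore gives, uniformly in $s$,
$$\frac d{ds}\mathcal F_N(s\varphi)\longrightarrow\frac s{24\pi}\int_{\mathbb T}\varphi\,\nabla^2\varphi=-\frac s{24\pi}\int_{\mathbb T}|\nabla\varphi|^2 .$$
Integrating over $s\in[0,1]$ completes the proof. ∎
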